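\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}\newcommand{\NN}{\mathbb N}\newcommand{\CC}{\mathbb C}
\newcommand{\GG}{\mathbb G}\newcommand{\KK}{\mathbb K}\newcommand{\kk}{\Bbbk}
\newcommand{\Oo}{\mathcal O}\newcommand{\Ss}{\mathcal S}\newcommand{\Mm}{\mathcal M}
\newcommand{\Nn}{\mathcal N}\newcommand{\Dd}{\mathcal D}\newcommand{\Aa}{\mathcal A}
\newcommand{\g}{\mathfrak g}\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\bi}{\mathbf i}\newcommand{\bm}{\mathbf m}\newcommand{\bs}{\mathbf s}
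\newcommand{\bx}{\mathbf x}\newcommand{\bw}{\mathbf w}\newcommand{\bb}{\mathbf b}
\newcommand{\br}{\mathbf r}\newcommand{\bbe}{\boldsymbol\beta}
\newcommand{\Sh}{\operatorname{Sh}}\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\res}{\operatorname{res}}\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title[Kernels of GKLO homomorphisms]
{Kernels of GKLO homomorphisms for Yangians, quantum affine and toroidal algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The GKLO homomorphisms represent shifted Yangians, shifted quantum affine algebras and
their toroidal analogues by difference operators. We prove that their kernels are
generated by the evident relations in the Cartan subalgebra. For Yangians with
$\hbar\ne0$, of any finite type and with any shift, this establishes the presentation
of truncated shifted Yangians expected by Kamnitzer, Webster, Weekes and Yacobi.
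The same proof gives the quantum affine version conjectured by Finkelberg and
Tsymbaliuk. It also yields presentations of the quantized Coulomb branch of any quiver
gauge theory with zero or generic masses, and of the spherical double affine Hecke
algebra of $GL_m$ as a quotient of the quantum toroidal algebra of $\mathfrak{gl}_1$.
The hypothesis $\hbar\ne0$ cannot be dropped.
\end{abstract}

\maketitle

\section*{Introduction}

Yangians and quantum loop algebras have parallel presentations, in which the spectral
parameter ranges over the additive and the multiplicative group, respectively.
Gautam and Toledano Laredo~\cite{GTL} turned this parallel into an isomorphism of
completions. Bershtein and Tsymbaliuk~\cite{BT} constructed such homomorphisms for
quantum toroidal algebras and affine Yangians of type $A$, and traced them to a simple
mechanism: near a given value of the spectral variables, the two shuffle products differ
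by invertible factors. Hence a question that can be localized in the spectral variables
should have one answer for all of these algebras.

We apply this principle to the other basic family of homomorphisms out of these algebras,
introduced by Gerasimov, Kharchev, Lebedev and Oblezin~\cite{GKLO} and extended
in~\cite{KWWY,BFN2,NW,FT1,T}. Let $\g$ be a simple Lie algebra, $\lambda$ a dominant
coweight, and $\mu=\lambda-\sum m_i\alpha_i^\vee$ with $m_i\in\NN$. The GKLO
homomorphism $\Phi^\lambda_\mu$ maps the shifted Yangian $Y_\mu$ to difference operators
in variables $w_{i,r}$, $1\le r\le m_i$. Its image, the \emph{truncated shifted Yangian},
quantizes a slice in the affine Grassmannian. In types $ADE$ it is the quantized Coulomb
branch of a quiver gauge theory~\cite{BFN2,W}. The Cartan subalgebra of $Y_\mu$ is
generated by the coefficients of series
$$A_i(u)=u^{m_i}\Big(1+\sum_{r>0}A_i^{(r)}u^{-r}\Big),\qquad\text{and}\qquad
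  \Phi^\lambda_\mu(A_i(u))=\prod_{r=1}^{m_i}(u-w_{i,r}).$$
So $A_i^{(r)}$ lies in the kernel for $r>m_i$. Do these elements generate it?

This question goes back to Kamnitzer, Webster, Weekes and Yacobi~\cite{KWWY}, see
also~\cite[Appendix B]{BFN2}. They showed that a positive answer would follow from the
reducedness of a certain scheme. This approach was developed in~\cite{KMW} and succeeded
in type $A$~\cite{KMWY}. It cannot succeed in general, because the scheme may be
non-reduced (see~\cite{BHY} and Remark~\ref{rem:E8}). The analogous statement for
shifted quantum affine algebras was conjectured by Finkelberg and
Tsymbaliuk~\cite[\S8]{FT1}. As far as we know, both questions have remained open outside
of type $A$. We answer them in all types.

\begin{thmA}
Let $\g,\lambda,\mu$ be arbitrary. If $\hbar\neq0$, then $\ker\Phi^\lambda_\mu$ is
generated by the elements $A_i^{(r)}$, $r>m_i$. Likewise, for generic $q$, the kernel of
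the GKLO homomorphism of the shifted quantum affine algebra is generated by its
intersection with the Cartan subalgebra.
\end{thmA}

\begin{thmB}
Let $Q$ be any quiver; loops and multiple edges are allowed. If $\hbar\ne0$ and the
masses of the edges are zero or generic, then the quantized Coulomb branch of $Q$ is the
quotient of the shifted Yangian of $Q$ by the elements $A_i^{(r)}$, $r>m_i$.
\end{thmB}

In Theorem B, the two halves of the Yangian are by definition the shuffle algebras of $Q$.
The Jordan and cyclic quivers give shifted versions of the affine Yangians of~\cite{BT}.
For the quantum toroidal algebras $\mathcal U^{(n)}_{q_1,q_2,q_3}$ of~\cite{BT}, we obtain:

\begin{thmC}
For generic $q_1,q_2$, the kernel of every GKLO homomorphism of
$\mathcal U^{(n)}_{q_1,q_2,q_3}$, or of its shifted versions, is generated by its
intersection with the Cartan subalgebra. In particular, this presents the spherical
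double affine Hecke algebra of $GL_m$ as a quotient of $\mathcal U^{(1)}_{q_1,q_2,q_3}$.
\end{thmC}

All three results follow from Theorem~\ref{main}. Its proof avoids the classical limit.
We filter the algebra by the number of raising and lowering generators, and view each of
these generators as moving one of the points $w_{i,r}$ by one step. Near any value of
the spectral variables, the shuffle algebra is spanned by the words that move points one
at a time, starting with the point in front. For these words the relations $A_i^{(r)}=0$
say precisely that the moving points are different members of the collection
$\{w_{i,r}\}$. This bounds the size of the quotient by the number of difference
monomials, which forces injectivity.

Restricting shuffle elements to strings of variables is a standard tool,
see~\cite{FHHSY,Neg1}, and our order on collections of strings refines the one of
Zelevinsky~\cite{Z}. The shuffle formula for GKLO homomorphisms (Lemma~\ref{lem:formula})
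comes from~\cite{FT2,T}. The surjectivity in Theorem B is due to Weekes~\cite{W} for
quivers without loops and multiple edges; see also~\cite{KN} and the related work of
Jindal and Negu\c{t}~\cite{JN}. Our contribution is the injectivity.

The paper has the following structure.

$\bullet$ Section~\ref{sec:def} introduces a class of algebras and homomorphisms which
contains all of the above.

$\bullet$ Section~\ref{sec:main} states the main theorem and reduces it to a dimension
estimate.

$\bullet$ Section~\ref{sec:local} describes shuffle algebras near a point and proves
that estimate.

$\bullet$ Section~\ref{sec:appl} deduces Theorems A, B, C and discusses the limit
$\hbar\to0$.


\section{Basic definitions and constructions}\label{sec:def}

Let $\kk$ be an algebraically closed field of characteristic zero. Statements over its
subfields follow by extension of scalars. Let $\GG$ be either the additive or the
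multiplicative group over $\kk$. \emph{We write the group law additively in both cases.}
Let $z$ be the standard coordinate on $\GG$, and put $\Oo=\kk[\GG]$ and
$\langle x,x'\rangle=z(x)-z(x')$.

\subsection{Quiver data}

\begin{defn}
A \emph{datum} consists of a finite set $I$ of colors, elements $\eta_i\in\GG$
$(i\in I)$, and a finite set of arrows $h\colon j\to i$ with weights $t_h\in\GG$ and a
fixed-point-free involution $h\mapsto\bar h$ reversing the arrows. We put
$\hbar_i=2\eta_i$ and require:
\begin{itemize}
\item[(C1)] $-t_h-t_{\bar h}\in\ZZ_{>0}\hbar_i\cap\ZZ_{>0}\hbar_j$ for every
$h\colon j\to i$;
\item[(C2)] there is a group homomorphism $\ell\colon\GG\to\mathbb R$ such that
$\ell(\eta_i)>0$ for every $i$, and $\ell(t_h+\eta_i+\eta_j)>0$ for every
$h\colon j\to i$.
\end{itemize}
\end{defn}

We fix such an $\ell$. For a loop $h$ at $i$, these conditions force
$t_h+t_{\bar h}=-\hbar_i$ and $-\ell(\hbar_i)<\ell(t_h)<0$. Therefore
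\begin{equation}\label{eq:loop}
  t_h\notin\ZZ\hbar_i\quad\text{for every loop }h\colon i\to i.
\end{equation}

\begin{ex}\label{ex:data}
(a) Let $\g$ be a simple Lie algebra with symmetrizers $d_i$, and let $\eta\in\GG$ have
infinite order. Put $\eta_i=d_i\eta$. For every pair of adjacent nodes take one pair of
opposite arrows, both of weight $-\max(d_i,d_j)\eta$. Any $\ell$ with $\ell(\eta)>0$
satisfies (C2).

(b) Let $Q$ be a quiver, $\GG$ the additive group and $\hbar=2\eta\neq0$. Take the double
of $Q$, with $\eta_i=\eta$ and $t_h=-\eta+\mathsf m_h$, where the \emph{masses} satisfy
$\mathsf m_{\bar h}=-\mathsf m_h$. Then (C2) asks for a $\mathbb Q$-linear $\ell$ with
$|\ell(\mathsf m_h)|<\ell(\eta)$ for all $h$ and $\ell(\eta)>0$. This holds whenever
$\hbar$ is not in the $\mathbb Q$-span of the masses, in particular for zero and for
generic masses.

(c) Let $\GG$ be the multiplicative group, $I=\ZZ/n\ZZ$ and $q_1q_2q_3=1$. Take
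$\hbar_i=q_2$, arrows $i\to i+1$ of weight $q_3$, and opposite arrows of weight $q_1$.
Then (C2) asks for $\ell(q_1),\ell(q_3)<0$, which is possible for generic parameters.
\end{ex}

\subsection{Shuffle algebras}

Fix a datum and units $u_{ij}\in\Oo\otimes\Oo$, and put
\begin{equation}\label{eq:zeta}
  \zeta_{ij}(x,x')=u_{ij}(x,x')
  \left(\frac{\langle x,x'+\hbar_i\rangle}{\langle x,x'\rangle}\right)^{\delta_{ij}}
  \prod_{h\colon j\to i}\langle x,x'+t_h\rangle .
\end{equation}
For $\beta\in\NN^I$, let $R_\beta$ be the ring of regular functions on
$\prod_i\GG^{\beta_i}/S_{\beta_i}$. For a word $\bi=(i_1,\dots,i_N)$ of degree $\beta$
and $\phi\in\Oo^{\otimes N}$, define
$$\Sh^+_\bi(\phi)=\Sym\Big(\phi\prod_{k<l}\zeta_{i_ki_l}(x_k,x_l)\Big),\qquad
  \Sh^-_\bi(\phi)=\Sym\Big(\phi\prod_{k<l}\zeta_{i_li_k}(x_l,x_k)\Big).$$
Here $x_k$ has color $i_k$, and $\Sym$ is the sum over the permutations of variables of
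the same color. The simple poles cancel in this sum, so
$\Sh^\pm_\bi\colon\Oo^{\otimes N}\to R_\beta$ are $R_\beta$-linear maps. The sum of their
images over all $\bi$ is an ideal $\Ss^\pm_\beta\subset R_\beta$. The spaces
$\bigoplus_\beta\Ss^\pm_\beta$ are the shuffle algebras generated by their elements of
degree one.

\subsection{Algebras of Drinfeld type}

Fix $\bm=(m_i)\in\NN^I$. Consider a $\kk$-algebra $Y$ generated by a commutative
subalgebra $Y^0$ and by elements $E_i[f],F_i[f]$ depending linearly on $f\in\Oo$. Put
$$E_\bi[f_1\otimes\dots\otimes f_N]=E_{i_N}[f_N]\cdots E_{i_1}[f_1],$$
so that the first letter acts first, and define $F_\bi[\phi]$ in the same way.

\begin{defn}
The algebra $Y$, together with series $A_i(u)\in u^{m_i}+u^{m_i-1}Y^0[[u^{-1}]]$, is
\emph{of Drinfeld type} if the following conditions hold.
\begin{itemize}
\item[(D0)] $Y^0E_i[\Oo]\subset E_i[\Oo]Y^0$ and $Y^0F_i[\Oo]\subset F_i[\Oo]Y^0$.
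\item[(D1)] With $\rho_i(u,x)=\dfrac{u-z(x+\eta_i)}{u-z(x-\eta_i)}$ expanded in $u^{-1}$,
we have
$$A_j(u)E_i[f]=E_i[f\rho_i^{\delta_{ij}}]A_j(u),\qquad
  A_j(u)F_i[f]=F_i[f\rho_i^{-\delta_{ij}}]A_j(u).$$
\item[(D2)] $[E_i[f],F_j[g]]\in Y^0$.
\item[(D3)] $\sum_\bi E_\bi[\phi_\bi]=0$ whenever $\sum_\bi\Sh^+_\bi(\phi_\bi)=0$, and
$\sum_\bi F_\bi[\phi_\bi]=0$ whenever $\sum_\bi\Sh^-_\bi(\phi_\bi)=0$.
\end{itemize}
\end{defn}

The right-hand side of the commutator in (D2), and with it the shift of the algebra,
will play no role.

\subsection{GKLO homomorphisms}

Let $w_{i,r}$ $(1\le r\le m_i)$ be the coordinates on $\GG^\bm=\prod_i\GG^{m_i}$, and let
$\Lambda=R_\bm$ be the ring of symmetric functions in them. Let $\KK\supset\kk(\GG^\bm)$
be a field with commuting automorphisms that extend the translations
$w_{i,r}\mapsto w_{i,r}+\hbar_i$. It may contain parameters or square roots of the
coordinates. The algebra of difference operators is
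$$\Dd=\bigoplus_{\nu\in\ZZ^\bm}D^\nu\,\KK,\qquad D^\nu=\prod D_{i,r}^{\nu_{i,r}},\qquad
  c(w)D_{i,r}=D_{i,r}\,c(\dots,w_{i,r}+\hbar_i,\dots).$$

\begin{defn}
A homomorphism $\Phi\colon Y\to\Dd$ is a \emph{GKLO homomorphism} if
$\Lambda\subset\Phi(Y^0)\subset\KK$, $\ \Phi(A_i(u))=\prod_r(u-z(w_{i,r}))$, and
\begin{equation}\label{eq:gklo}
  \Phi(E_i[f])=\sum_rD_{i,r}\,c^+_{i,r}\,f(w_{i,r}+\eta_i),\qquad
  \Phi(F_i[f])=\sum_rD_{i,r}^{-1}\,c^-_{i,r}\,f(w_{i,r}-\eta_i)
\end{equation}
for some nonzero $c^\pm_{i,r}\in\KK$.
\end{defn}


\section{Main result}\label{sec:main}

\subsection{The statement}

\begin{thm}\label{main}
Let $Y$ be an algebra of Drinfeld type and $\Phi\colon Y\to\Dd$ a GKLO homomorphism.
Then the two-sided ideal $\ker\Phi$ is generated by $Y^0\cap\ker\Phi$. Moreover,
$\Phi(Y)$ is a projective right $\Phi(Y^0)$-module.
\end{thm}

\subsection{The modules $\Mm_{\bbe}$}

Fix $\bbe=(\beta^+,\beta^-)\in\NN^I\times\NN^I$, and put $N^\pm=\sum_i\beta^\pm_i$. Let
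$\bi^\pm$ be words of degrees $\beta^\pm$, with variables $x^\pm_1,\dots,x^\pm_{N^\pm}$.
For $0\le k\le N^+$ and $0\le l\le N^-$, consider the rational function
\begin{equation}\label{eq:Akl}
  A_i^{k,l}(u)=\prod_{r=1}^{m_i}(u-z(w_{i,r}))
  \prod_{k'\le k,\ i^+_{k'}=i}\rho_i(u,x^+_{k'})
  \prod_{l'\le l,\ i^-_{l'}=i}\rho_i(u,x^-_{l'})^{-1}.
\end{equation}
Let $\fa_{\bi^+,\bi^-}\subset\Oo^{\otimes N^+}\otimes\Oo^{\otimes N^-}\otimes\Lambda$ be
the ideal generated by the coefficients of the negative powers of $u$ in the expansions
of all $A_i^{k,l}(u)$ at infinity. Modulo this ideal, the denominator of~\eqref{eq:Akl}
divides its numerator. Define
$$\Mm_{\bbe}=\big(\Ss^+_{\beta^+}\otimes\Ss^-_{\beta^-}\otimes\Lambda\big)\Big/
  \sum_{\bi^+,\bi^-}(\Sh^+_{\bi^+}\otimes\Sh^-_{\bi^-}\otimes1)(\fa_{\bi^+,\bi^-}).$$
This is a module over $R_{\beta^+}\otimes R_{\beta^-}\otimes\Lambda$. We compare it with
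the finite set
$$\Nn_{\bbe}=\Big\{\nu\in\ZZ^\bm\ \Big|\ \sum_r\max(\pm\nu_{i,r},0)=\beta^\pm_i
  \text{ for all }i\in I\Big\}.$$

\begin{lem}\label{lem:finite}
The $\Lambda$-module $\Mm_{\bbe}$ is finitely generated.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:finite}]
It suffices to show that the quotient by each $\fa_{\bi^+,\bi^-}$ is finite over
$\Lambda$. Put $i=i^+_k$ and $\xi=z(x^+_k-\eta_i)$. In this quotient, the numerator of
$A_i^{k,0}(u)$ vanishes at $u=\xi$. Its factor $\xi-z(x_k^++\eta_i)$ is a unit, since
$\hbar_i\ne0$. Hence
$$\prod_r(\xi-z(w_{i,r}))\prod_{k'<k,\ i^+_{k'}=i}(\xi-z(x^+_{k'}+\eta_i))=0 .$$
This is a monic equation for $\xi$ over the ring generated by $\Lambda$ and the earlier
variables. In the multiplicative case its constant term is a unit, so $\xi^{-1}$ is
integral too. The variables $x^-_l$ are treated in the same way, using $A_i^{0,l}(u)$.
\end{proof}

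The following estimate is the core of the paper. It is proved in Section~\ref{sec:local}.

\begin{prop}\label{prop:bound}
The fiber of $\Mm_{\bbe}$ at any closed point of $\operatorname{Spec}\Lambda$ has
dimension at most $|\Nn_{\bbe}|$.
\end{prop}

\subsection{Proof of Theorem~\ref{main}}

Let $\bar Y$ be the quotient of $Y$ by the ideal generated by $Y^0\cap\ker\Phi$. The
image of $Y^0$ in $\bar Y$ is identified with $\Lambda'=\Phi(Y^0)$, and in $\bar Y$ each
$A_i(u)$ is the polynomial $\prod_r(u-z(w_{i,r}))$. Filter $\bar Y$ by the number of
factors $E_i[f],F_i[f]$, placing $\Lambda'$ in degree zero.

\medskip\noindent
$\bullet$ \emph{Step 1: spanning.}
By (D2), the $E$'s commute with the $F$'s in $\gr\bar Y$. Together with (D0) and (D3),
this shows that the assignment
$$\Sh^+_{\bi^+}(\phi^+)\otimes\Sh^-_{\bi^-}(\phi^-)\otimes c\ \longmapsto\
  E_{\bi^+}[\phi^+]\,F_{\bi^-}[\phi^-]\,c$$
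defines a surjection from
$\bigoplus_{N^++N^-=N}\Ss^+_{\beta^+}\otimes\Ss^-_{\beta^-}\otimes\Lambda'$ onto
$\gr_N\bar Y$.

In such a product we may reorder the factors so that the first $k$ letters of $\bi^+$ and
the first $l$ letters of $\bi^-$ stand to the right of all the other letters. Insert
$A_i(u)$ between the two groups, and move it to the right end by (D1). The effect is to
multiply $\phi^+\otimes\phi^-\otimes c$ by $A_i^{k,l}(u)$. Since $A_i(u)$ contains no
negative powers of $u$, the ideals $\fa_{\bi^+,\bi^-}$ are sent to zero. We obtain a
surjection of right $\Lambda'$-modules
\begin{equation}\label{eq:span}
  \bigoplus_{N^++N^-=N}\Mm_{\bbe}\otimes_\Lambda\Lambda'\ \longrightarrow\ \gr_N\bar Y .
\end{equation}

\noindent
$\bullet$ \emph{Step 2: symbols.}
Filter $\Dd$ by $|\nu|=\sum|\nu_{i,r}|$. The induced map $\bar Y\to\Dd$ preserves the
filtrations. By~\eqref{eq:gklo},
\begin{equation}\label{eq:word}
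  \Phi\big(E_{\bi^+}[\phi^+]F_{\bi^-}[\phi^-]\big)=
  \sum_{\br}D^{\nu(\br)}\,c_\br\,(\phi^+\otimes\phi^-)(\bx_\br),\qquad c_\br\in\KK^\times .
\end{equation}
Here $\br$ runs over the ways to choose an index $r$ for every letter. Each coordinate of
the point $\bx_\br\in\GG^N(\KK)$ is a translate of the chosen variable $w_{i,r}$, so these
points are pairwise distinct. The exponents $\nu(\br)$ with $|\nu(\br)|=N$ are exactly
the elements of $\Nn_{\bbe}$. Thus the composition of~\eqref{eq:span} with $\gr\Phi$ is a
direct sum of maps
$$\sigma_{\bbe}\colon\Mm_{\bbe}\otimes_\Lambda\Lambda'\longrightarrow
  \bigoplus_{\nu\in\Nn_{\bbe}}D^\nu\KK ,$$
the sets $\Nn_{\bbe}$ being pairwise disjoint. Functions from $\Oo^{\otimes N}\otimes\KK$
take arbitrary values at the points $\bx_\br$. Hence the $\KK$-linear extension of
$\sigma_{\bbe}$ is surjective, and $\dim_\KK\Mm_{\bbe}\otimes_\Lambda\KK\ge|\Nn_{\bbe}|$.

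\medskip\noindent
$\bullet$ \emph{Step 3: comparison.}
By Lemma~\ref{lem:finite}, Proposition~\ref{prop:bound} and Nakayama's lemma,
$\Mm_{\bbe}$ is locally a quotient of a free $\Lambda$-module of rank $|\Nn_{\bbe}|$.
By Step~2 the kernel of such a presentation is torsion, and so it is zero. Therefore
$\Mm_{\bbe}$ is projective of rank $|\Nn_{\bbe}|$, and the $\KK$-linear extension of
$\sigma_{\bbe}$ is bijective. As $\Mm_{\bbe}\otimes_\Lambda\Lambda'$ embeds into
$\Mm_{\bbe}\otimes_\Lambda\KK$, the map $\sigma_{\bbe}$ is injective.

It follows that~\eqref{eq:span} is an isomorphism and that $\gr\Phi$ is injective on
$\gr\bar Y$. So $\bar Y\simeq\Phi(Y)$. The graded pieces of $\bar Y$ are projective over
$\Lambda'$, and hence so is $\bar Y$. \qed


\section{Shuffle algebras near a point}\label{sec:local}

\subsection{Strings}

Fix a closed point $\bx$ of $\operatorname{Spec}R_\beta$, that is, a multiset of $N$
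elements of $I\times\GG$. Let $\widehat R$ and $\widehat\Ss\subset\widehat R$ be the
completions of $R_\beta$ and $\Ss^+_\beta$ at $\bx$. The completion of $\Oo^{\otimes N}$
at $\bx$ is a product of complete local rings. Therefore $\widehat\Ss$ is spanned by the
elements $\Sh_\bb(\phi)$, where $\bb=(b_1,\dots,b_N)$ is an ordering of the multiset
$\bx$ and $\phi$ is a formal function at the corresponding point of $\GG^N$.

The \emph{string} of color $i$, origin $v\in\GG$ and length $k\geq1$ is the sequence of
\emph{boxes}
$$v+\eta_i,\quad v+3\eta_i,\quad\dots,\quad v+(2k-1)\eta_i$$
of color $i$. It records $k$ consecutive steps of a point that starts at $v$. A
\emph{type} is a multiset $\bs$ of strings whose boxes together form $\bx$. There are
finitely many types.

Choose a total order on the pairs $(i,v)$ such that $\ell(v)<\ell(v')$ implies
$(i,v)<(j,v')$. Order strings first by $(i,v)$ and then by length. We list the strings of
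a type as $s_1\ge\dots\ge s_n$, denote their origins by $v_1,\dots,v_n$, and compare types
lexicographically. Let $S_\bs\subset S_n$ be the group that permutes equal strings.

Let $y_a$ be a variable in the formal neighborhood of $v_a$, and let $\kk[[y]]$ be the
ring of formal functions in $y_1,\dots,y_n$. Substituting $x_b=b+y_a-v_a$ for every box
$b$ of $s_a$ gives a homomorphism
$$\res_\bs\colon\widehat R\longrightarrow\kk[[y]]^{S_\bs}.$$
The elements $\delta_{aa'}=\langle y_a-v_a,\,y_{a'}-v_{a'}\rangle$, $a<a'$, are pairwise
non-associate primes of $\kk[[y]]$. For $b\in s_a$, $b'\in s_{a'}$ and $t\in\GG$, the
function $\langle x_b,x_{b'}+t\rangle$ is a unit if $b\ne b'+t$, and a unit multiple of
$\delta_{aa'}$ otherwise. The same holds with $b$ and $b'$ interchanged.

Regard boxes of different strings as different, and omit the colors from the notation for
$\zeta$. In the fraction field of $\kk[[y]]$, we have
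\begin{equation}\label{eq:res}
  \res_\bs\Sh_\bb(\phi)=\sum_\sigma\phi(x_{\sigma(1)},\dots,x_{\sigma(N)})
  \prod_{k<l}\zeta(x_{\sigma(k)},x_{\sigma(l)}),
\end{equation}
where $\sigma$ runs over the enumerations of the boxes of $\bs$ in which $\sigma(k)$ has
the color and position of $b_k$. Call $\sigma$ \emph{admissible} if it lists the boxes of
each string in their natural order. Only admissible $\sigma$ contribute
to~\eqref{eq:res}, because $\zeta_{ii}(x+\hbar_i,x)=0$. For such $\sigma$, the factors
involving two boxes of one string are units, by (C2) and~\eqref{eq:loop}.

\subsection{Orders of vanishing}

For $a<a'$, let $n_{aa'}\in\ZZ$ be the order along $\delta_{aa'}$ of
$$\prod_{b\in s_a,\ b'\in s_{a'}}\zeta(x_b,x_{b'}).$$
Call two strings \emph{collinear} if they have the same color $i$ and their origins differ
by an element of $\ZZ\hbar_i$. In this case we identify $s_a$ and $s_{a'}$ with intervals
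of integers $[k,l]$ and $[k',l']$, where $k'\le k$. They are \emph{linked} if
$k'<k\le l'+1\le l$.

\begin{lem}\label{lem:orders}
Let $a<a'$.

(a) If $s_a,s_{a'}$ are collinear, then $n_{aa'}=-1$ when they are equal, $n_{aa'}=1$ when
they are linked, and $n_{aa'}=0$ otherwise.

(b) If they are not collinear, then $n_{aa'}\geq0$, and $\delta_{aa'}^{n_{aa'}}$ divides
every element of $\res_\bs\widehat\Ss$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:orders}]
(a) By~\eqref{eq:loop} the arrows do not contribute, so
$$n_{aa'}=\big|[k-1,l-1]\cap[k',l']\big|-\big|[k,l]\cap[k',l']\big|
  =\mathbf 1_{k-1\in[k',l']}-\mathbf 1_{l\in[k',l']}.$$
If $k'=k$, then $l'\le l$, and this equals $-\mathbf 1_{l'=l}$. If $k'<k$, it equals
$\mathbf 1_{k-1\le l'<l}$.

(b) Let $i,j$ be the colors of $s_a,s_{a'}$. Now only the arrows contribute, and $n_{aa'}$
is the number of triples $(h,b,b')$ with $h\colon j\to i$, $b\in s_a$, $b'\in s_{a'}$ and
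$b=b'+t_h$. No term of~\eqref{eq:res} has a denominator divisible by $\delta_{aa'}$. So it
suffices to assign to each triple its own vanishing factor in the term of a given
admissible $\sigma$.

If $b$ precedes $b'$ in $\sigma$, take the factor $\langle x_b,x_{b'}+t_h\rangle$ of
$\zeta(x_b,x_{b'})$. Suppose that $b'$ precedes $b$, and put $b''=b+t_{\bar h}$. By (C1),
$b'-b''\in\ZZ_{>0}\hbar_j$. By (C2) and the inequality $\ell(v_a)\ge\ell(v_{a'})$,
$$\ell(b'')\ge\ell(v_a+\eta_i+t_{\bar h})>\ell(v_{a'}-\eta_j).$$
Hence $b''$ is a box of $s_{a'}$. It precedes $b'$ by admissibility, so it precedes $b$.
Take the factor $\langle x_{b''},x_b+t_{\bar h}\rangle$ of $\zeta(x_{b''},x_b)$. A triple
is determined by $(h,b)$, and the two cases differ in which string contains the earlier
box. So different triples receive different factors.
\end{proof}

Define
$$P_\bs=\prod_{a<a',\ s_a\ne s_{a'}}\delta_{aa'}^{\,n_{aa'}}\ \in\ \kk[[y]]^{S_\bs}.$$

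\begin{lem}\label{lem:div}
Let $\psi\in\widehat\Ss$ satisfy $\res_{\bs'}\psi=0$ for all $\bs'<\bs$. Then
$\res_\bs\psi\in P_\bs\,\kk[[y]]^{S_\bs}$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:div}]
By Lemma~\ref{lem:orders}, it remains to show that $\delta_{aa'}$ divides $\res_\bs\psi$
when $s_a=[k,l]$ and $s_{a'}=[k',l']$ are linked. Let $\bs'$ be obtained from $\bs$ by
replacing these strings with $[k',l]$ and $[k,l']$, the latter being omitted if empty.
The new strings and $s_{a'}$ are all smaller than $s_a$, so $\bs'<\bs$. On the divisor
$\delta_{aa'}=0$ the boxes of $s_a$ and $s_{a'}$ are displaced by the same amount, and can
be regrouped into the new strings. Thus the restriction of $\res_\bs\psi$ to this divisor
is a specialization of $\res_{\bs'}\psi=0$.
\end{proof}

\subsection{Standard words}

Let $\bb_\bs$ be the ordering of $\bx$ that lists the boxes of $s_1$ in their natural
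order, then those of $s_2$, and so on. We call these blocks the \emph{rows} of $\bb_\bs$.

\begin{lem}\label{lem:tri}
Let $\bs'\le\bs$, and let $\sigma$ be an admissible enumeration of the boxes of $\bs'$
that matches $\bb_\bs$. Then $\bs'=\bs$, and $\sigma$ identifies each row with a whole
string. In particular, such enumerations are indexed by $S_\bs$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:tri}]
By admissibility, $\sigma(1)$ is the first box of a string $s$ of $\bs'$, which has the
color and origin of $s_1$. All strings of $\bs'$ are at most $s_1$, so none of them has an
origin $v$ with $\ell(v)>\ell(v_1)$. Therefore no further letter of the first row can be
the first box of a string. The box preceding it in its string must have occurred earlier,
and the only earlier letter at that position is the previous one. Thus the first row is an
initial segment of $s$. Since $s\le s_1$, it is all of $s$, and $s=s_1$. Remove this row
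and this string, and proceed by induction.
\end{proof}

We regard $\kk[[y]]$ as a subring of the ring of formal functions at $\bb_\bs$, by letting
$y_a+\eta_i$ be the variable of the first letter of the $a$-th row, where $i$ is the color
of that row.

\begin{prop}\label{prop:dec}
There are elements $\epsilon_\bs\in\kk[[y]]$ such that the maps
$$\Theta_\bs\colon\kk[[y]]^{S_\bs}\to\widehat\Ss,\qquad
  \Theta_\bs(f)=\Sh_{\bb_\bs}(\epsilon_\bs f),$$
satisfy $\res_\bs\Theta_\bs(f)=P_\bs f$ and $\res_{\bs'}\Theta_\bs(f)=0$ for $\bs'<\bs$.
Moreover,
$$\widehat\Ss=\bigoplus_\bs\Theta_\bs\big(\kk[[y]]^{S_\bs}\big).$$
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:dec}]
The vanishing for $\bs'<\bs$ follows from~\eqref{eq:res} and Lemma~\ref{lem:tri}. By
Lemmas~\ref{lem:tri} and~\ref{lem:orders}(a), there is a unit $U\in\kk[[y]]$ such that
$$\res_\bs\Sh_{\bb_\bs}(\phi)=\sum_{\tau\in S_\bs}\tau\Big(\frac{\phi\,U\,P_\bs}{V}\Big),
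  \qquad V=\prod_{a<a',\ s_a=s_{a'}}\delta_{aa'},$$
for all $\phi\in\kk[[y]]$. So we can take $\epsilon_\bs=V/(|S_\bs|\,U)$.

Given $\psi\in\widehat\Ss$, let $\bs$ be the smallest type with $\res_\bs\psi\neq0$. By
Lemma~\ref{lem:div} we have $\res_\bs\psi=P_\bs f$ with $f$ invariant. Then
$\psi-\Theta_\bs(f)$ restricts to zero on all types that are at most $\bs$. After finitely
many steps all the restrictions vanish. What remains is zero, because $\res_\bs$ is
injective for the type whose strings all have length one. The sum is direct by
triangularity.
\end{proof}

\begin{rem}\label{rem:minus}
The substitution $x\mapsto-x$ turns $\Sh^-$ into $\Sh^+$ for the datum with all arrows
reversed, which again satisfies (C1) and (C2). So Proposition~\ref{prop:dec} also holds for
$\Ss^-_\beta$. In this case the string with origin $v$ consists of the boxes
$v-\eta_i,v-3\eta_i,\dots$, and the rows are listed in the order of weakly increasing
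$\ell(v)$.
\end{rem}

\subsection{Proof of Proposition~\ref{prop:bound}}

Fix a closed point of $\operatorname{Spec}\Lambda$, represented by
$\bw=(w_{i,r})\in\GG^\bm$, and let $n_{i,v}$ be the number of indices $r$ with
$w_{i,r}=v$. From now on, the $w_{i,r}$ in~\eqref{eq:Akl} are these constants.

By Lemma~\ref{lem:finite}, the fiber $\Mm_{\bbe}(\bw)$ is a finite-dimensional
$R_{\beta^+}\otimes R_{\beta^-}$-module. So it is the direct sum of its completions at the
closed points $(\bx^+,\bx^-)$. By Proposition~\ref{prop:dec} and Remark~\ref{rem:minus},
each completion is spanned by the images of the maps
\begin{equation}\label{eq:theta}
  \Theta_{\bs^+}\otimes\Theta_{\bs^-}\colon\ \kk[[y^+,y^-]]^{S_{\bs^+}\times S_{\bs^-}}
  \longrightarrow\Mm_{\bbe}(\bw),
\end{equation}
where $\bs^\pm$ are types for $\bx^\pm$. Fix such a pair of types. For
$(i,v)\in I\times\GG$, put
$$Q_{i,v}(u)=\prod_a(u-z(y_a)),$$
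the product being over the strings of both $\bs^+$ and $\bs^-$ that have color $i$ and
origin $v$. Let $\fb\subset\kk[[y^+,y^-]]$ be the ideal generated by the coefficients of
the remainders of $(u-z(v))^{n_{i,v}}$ modulo $Q_{i,v}(u)$, for all $(i,v)$.

Let $\widehat\fa$ be the completion of $\fa_{\bi^+,\bi^-}$ at the pair of standard words
$(\bb_{\bs^+},\bb_{\bs^-})$. We claim that $\fb\subset\widehat\fa$. Fix $(i,v)$. Let $k$ be
the number of letters in the rows of $\bb_{\bs^+}$ whose color and origin are at least
$(i,v)$ in the chosen order. These rows form an initial segment of the word. They include
all rows of color $i$ with origin $v$, and their origins $v'$ satisfy
$\ell(v')\ge\ell(v)$. Define $l$ in the same way for $\bb_{\bs^-}$, so that the origins of
the corresponding rows satisfy $\ell(v')\le\ell(v)$.

Consider $A_i^{k,l}(u)$. Its denominator is divisible by $Q_{i,v}(u)$, which collects the
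factors coming from the first letters of the rows of color $i$ with origin $v$. The roots
of its numerator are the $z(w_{i,r})$, the $z(x^+_{k'}+\eta_i)$ and the
$z(x^-_{l'}-\eta_i)$. At the closed point we have
$$\ell(x^+_{k'}+\eta_i)>\ell(v)>\ell(x^-_{l'}-\eta_i).$$
So the numerator is $(u-z(v))^{n_{i,v}}$ times a polynomial that is invertible modulo
$Q_{i,v}(u)$. Modulo $\widehat\fa$, the denominator divides the numerator. Hence
$Q_{i,v}(u)$ divides $(u-z(v))^{n_{i,v}}$ modulo $\widehat\fa$, which proves the claim.

Consequently~\eqref{eq:theta} factors through
$(\kk[[y^+,y^-]]/\fb)^{S_{\bs^+}\times S_{\bs^-}}$. This ring is a tensor product over the
pairs $(i,v)$. Let $k_1,\dots,k_p$ be the multiplicities of the distinct strings of color
$i$ and origin $v$, where strings of $\bs^+$ and of $\bs^-$ count as distinct. Put
$k_0=n_{i,v}-k_1-\dots-k_p$. If $k_0<0$, the factor attached to $(i,v)$ is zero.
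Otherwise it is the standard presentation of the cohomology ring of the variety of flags
in $\CC^{n_{i,v}}$ with steps $k_0,k_1,\dots,k_p$, and its dimension is
$$\frac{n_{i,v}!}{k_0!\,k_1!\cdots k_p!}.$$

Now every $\nu\in\Nn_{\bbe}$ determines a pair of types. Namely, each index $(i,r)$ with
$\pm\nu_{i,r}>0$ contributes to $\bs^\pm$ the string of color $i$, origin $w_{i,r}$ and
length $|\nu_{i,r}|$. The product of the above multinomial coefficients is exactly the
number of $\nu$ that give the pair $(\bs^+,\bs^-)$. Summing over all points
$(\bx^+,\bx^-)$ and all pairs of types, we obtain
$\dim\Mm_{\bbe}(\bw)\le|\Nn_{\bbe}|$. \qed


\section{Applications}\label{sec:appl}

\subsection{The shuffle formula}

Put $\mathsf e_{i,r}=D_{i,r}c^+_{i,r}$ and $x_{i,r}=w_{i,r}+\eta_i$. Consider the exchange
relations
\begin{equation}\label{eq:exch}
  \mathsf e_{j,s}\,\mathsf e_{i,r}\;\zeta_{ij}(x_{i,r},x_{j,s})^{-1}=
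  \mathsf e_{i,r}\,\mathsf e_{j,s}\;\zeta_{ji}(x_{j,s},x_{i,r})^{-1},
  \qquad(i,r)\ne(j,s).
\end{equation}
They hold whenever the operators~\eqref{eq:gklo} satisfy Drinfeld's quadratic relations,
as one sees from the coefficient of $D_{i,r}D_{j,s}$. For $\nu\in\NN^\bm$, let $\bx_\nu$
be the collection of the boxes of the strings with origins $w_{i,r}$ and lengths
$\nu_{i,r}$.

\begin{lem}[cf.~\cite{FT2,T}]\label{lem:formula}
If~\eqref{eq:exch} holds, then there are $c_\nu\in\KK^\times$ such that, for every word
$\bi$ of degree $\beta$,
$$\Phi(E_\bi[\phi])=\sum_{\nu\in\Nn_{(\beta,0)}}D^\nu\,c_\nu\,\Sh^+_\bi(\phi)(\bx_\nu).$$
The analogous statement holds for the $F$'s.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:formula}]
The terms of~\eqref{eq:word} with $\nu(\br)=\nu$ correspond to the admissible enumerations
of the boxes of $\bx_\nu$ that have color sequence $\bi$. By~\eqref{eq:exch}, the ratio of
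$c_\br$ to $\prod_{k<l}\zeta_{i_ki_l}(x_k,x_l)$ does not change when two adjacent boxes of
different strings are swapped. Such swaps connect all admissible enumerations. So this
ratio is a constant $c_\nu$, and it remains to apply~\eqref{eq:res}.
\end{proof}

\subsection{Proof of Theorem A}

We use the datum of Example~\ref{ex:data}(a). The GKLO homomorphisms for shifted Yangians
are constructed in~\cite{GKLO,KWWY,BFN2,NW}. Those for the adjoint form of shifted quantum
affine algebras are constructed in~\cite{FT1}. After a translation of the variables
$w_{i,r}$, they have the form~\eqref{eq:gklo}. Their flavor parameters may be numbers or
central variables; in the latter case we include them in $Y^0$ and in $\KK$.

Conditions (D0) and (D2) are among the defining relations. Condition (D1) is the standard
commutation rule for the series $A_i(u)$ of~\cite{GKLO}. In the quantum affine case we use
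the series $A_i^+$ of~\cite{FT1}, normalized to be monic.

It remains to check (D3). The relations among the $E$'s do not depend on the shift, and
the $F$'s satisfy the opposite relations. So we need the algebra defined by Drinfeld's
quadratic and Serre relations to embed into the shuffle algebra. For quantum loop algebras
of finite type with generic $q$, this is part of the main theorem of~\cite{NT}.

For Yangians, this algebra is the positive half of the unshifted Yangian $Y_0$. Let $X$ be
a nonzero element of it with zero shuffle image. By Lemma~\ref{lem:formula}, all the
homomorphisms $\Phi^\lambda_0$ kill $X$. We use two facts from~\cite{KWWY}. First, $Y_0$
has a filtration whose associated graded is the ring of functions on $G_1[[t^{-1}]]$.
Second, the symbol of any element of $\ker\Phi^\lambda_0$ vanishes on the slice
$\mathrm{Gr}^{\bar\lambda}_0\subset G_1[[t^{-1}]]$. The union of these slices is the dense
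subgroup $G_1[t^{-1}]$. So the symbol of $X$ is zero, a contradiction.

Thus Theorem~\ref{main} applies. For Yangians, $Y^0$ is the polynomial ring in the
$A_i^{(r)}$ over the ring of parameters. The $A_i^{(r)}$ with $r\le m_i$ have
algebraically independent images, and the others map to zero. Hence $Y^0\cap\ker\Phi$ is
generated by the $A_i^{(r)}$ with $r>m_i$. \qed

\medskip
In the quantum affine case, the relations in $Y^0\cap\ker\Phi$ express that the two series
$A_i^\pm$ are, up to normalization, one polynomial of degree $m_i$. This is the form of the
kernel conjectured in~\cite[\S8]{FT1}.

\subsection{Coulomb branches}\label{sec:coulomb}

We use the datum of Example~\ref{ex:data}(b), with any masses that satisfy (C2). Let
$\Omega$ be the set of arrows of $Q$ inside its double, and take
$u_{ij}=(-1)^{\#\{h\colon j\to i,\ h\notin\Omega\}}$ in~\eqref{eq:zeta}. Fix monic
polynomials $\mathsf R_i(u)$, whose degrees are the framing dimensions.

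Define the \emph{shifted Yangian} $Y_Q$ as follows. Its generators are commuting elements
$A_i^{(r)}$ $(r>0)$ and elements $E_i[f],F_i[f]$. Its relations are (D1), (D3) and
\begin{equation}\label{eq:EF}
  [F_j[g],E_i[f]]=\delta_{ij}\,\gamma_i\cdot[u^{-1}]\left(f(u)g(u)\,
  \frac{\mathsf R_i(u)\prod_{h\colon k\to i}A_k(u-\eta-t_h)}{A_i(u-\eta)A_i(u+\eta)}\right).
\end{equation}
Here $[u^{-1}]$ takes the coefficient of $u^{-1}$, and
$\gamma_i=\hbar\prod_{h\in\Omega,\ h\colon i\to i}(-t_h/t_{\bar h})$. This algebra is of
Drinfeld type.

Let $\Aa$ be the quantized Coulomb branch~\cite{BFN1} of $Q$ with gauge group
$\prod GL(m_i)$ and the above framing. We specialize its equivariant parameters to $\hbar$,
the masses, and the roots of the $\mathsf R_i$. The following is the precise form of
Theorem B.

\begin{thm}\label{thm:coulomb}
$\Aa\simeq Y_Q/\big(A_i^{(r)}\mid r>m_i\big)$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:coulomb}]
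Define $\Phi$ by $A_i(u)\mapsto\prod_r(u-w_{i,r})$ and by~\eqref{eq:gklo}, with
\begin{align*}
  c^+_{i,r}&=\frac{\prod_{h\in\Omega,\ h\colon j\to i}\ \prod_s(w_{i,r}-w_{j,s}-t_h)}
                 {\prod_{s\ne r}(w_{i,r}-w_{i,s})},\\
  c^-_{i,r}&=\frac{\mathsf R_i(w_{i,r}-\eta)
                 \prod_{h\notin\Omega,\ h\colon j\to i}\ \prod_s(w_{i,r}-w_{j,s}+t_{\bar h})}
                 {\prod_{s\ne r}(w_{i,r}-w_{i,s})}.
\end{align*}
Relation (D1) is clear. Comparing linear factors with the help of $t_h+t_{\bar h}=-\hbar$
gives~\eqref{eq:exch} and its analogue for the $F$'s. So (D3) holds by
Lemma~\ref{lem:formula}. In the commutator~\eqref{eq:EF}, the terms that move two different
points cancel. The remaining terms are $\gamma_i$ times the residues, at
$u=w_{i,r}\pm\eta$, of the rational function in parentheses. Thus $\Phi$ is a GKLO
homomorphism. By Theorem~\ref{main}, its kernel is generated by the $A_i^{(r)}$ with
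$r>m_i$.

To identify the image we use the following facts, see~\cite[Appendix A]{BFN2}
and~\cite[\S3]{W}. The algebra $\Aa$ embeds into $\Dd$, and it is generated by $\Lambda$
and the dressed minuscule monopole operators. Up to signs and conventions for the shifts,
these are the operators
\begin{equation}\label{eq:monopole}
  \sum_{J}\Big(\prod_i\prod_{r\in J_i}D_{i,r}\Big)\,\phi\big((w_{i,r}+\eta)_{r\in J_i}\big)\,
  \frac{\prod_{h\in\Omega,\ h\colon j\to i}\ \prod_{r\in J_i,\ s\notin J_j}(w_{i,r}-w_{j,s}-t_h)}
       {\prod_i\prod_{r\in J_i,\ s\notin J_i}(w_{i,r}-w_{i,s})}
\end{equation}
and their counterparts built from $D^{-1}_{i,r}$ and $c^-_{i,r}$. Here $\beta\in\NN^I$,
$\phi\in R_\beta$, and $J$ runs over the collections of subsets
$J_i\subset\{1,\dots,m_i\}$ with $|J_i|=\beta_i$. In particular,
$\Phi(Y_Q)\subset\Aa$.

For the opposite inclusion, put
$\Pi_\beta=\prod_i\prod_{r\ne s}(x_{i,r}-x_{i,s}-\hbar)\in R_\beta$. Apply
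Proposition~\ref{prop:dec}, at any point, to the type $\bs$ whose strings all have length
one. We have $\ell(t_h)<0$ for all $h$, so $n_{aa'}=0$ for non-collinear strings.
Therefore $P_\bs$ is a unit multiple of $\Pi_\beta$, and
$\Pi_\beta\widehat R\subset\widehat\Ss$. Since the point is arbitrary,
$\Pi_\beta R_\beta\subset\Ss^+_\beta$.

Apply Lemma~\ref{lem:formula} to $\Pi_\beta\phi$. Only the exponents $\nu\in\{0,1\}^\bm$
contribute, because $\Pi_\beta$ vanishes on strings of length at least two. For such $\nu$,
multiply the operators $\mathsf e_{i,r}$ with $\nu_{i,r}=1$ in any order. Up to a nonzero
constant depending only on $\beta$, the factors involving two moving points give
$\prod_{k<l}\zeta_{i_ki_l}(x_k,x_l)/\Pi_\beta$. The remaining factors give the fraction
in~\eqref{eq:monopole}. So the image of $\Pi_\beta\phi$ is a nonzero multiple
of~\eqref{eq:monopole}. The same argument applies to the $F$'s.
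\end{proof}

\begin{cor}
A $Y_Q$-module factors through the quantized Coulomb branch if and only if every $A_i(u)$
acts on it by a polynomial in $u$.
\end{cor}

For quivers of type $ADE$, the algebra $Y_Q$ is the usual shifted Yangian, by the proof of
Theorem A. For the Jordan quiver, $\Aa$ is a spherical trigonometric or cyclotomic rational
Cherednik algebra, and Theorem~\ref{thm:coulomb} determines the kernel of the surjection of
Kodera and Nakajima~\cite{KN}.

\subsection{Proof of Theorem C}

Take $q_1,q_2$ algebraically independent, and use the datum of Example~\ref{ex:data}(c).
The shuffle kernels of~\cite[\S5]{BT} differ from~\eqref{eq:zeta} only by units and by
denominators $z-w$ that do not depend on the order of the letters. So (D3) holds by
Negu\c{t}'s theorem~\cite{Neg1,Neg2}, as recalled in~\cite[\S5]{BT}. Conditions (D0) and
(D2) are defining relations.

In the notation of~\cite{BT}, we have $[h_{i,k},e_{j,l}]=b_n(i,j;k)e_{j,l+k}$. For $k>0$,
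the eigenvalues of the circulant matrix $(b_n(i,j;k))_{i,j}$ are nonzero multiples of
$(1-q_2^k)(1-\omega q_1^k)(1-\omega^{-1}q_3^k)$, where $\omega^n=1$. So this matrix is
invertible. Hence there are series $A_i(u)$ satisfying (D1), for which the coefficients of
$\log(u^{-m_i}A_i(u))$ are linear combinations of the $h_{j,k}$ and constants. None of this
depends on the shift. Therefore Theorem~\ref{main} applies to every GKLO homomorphism, in
particular to those constructed in~\cite{T}.

For $n=1$, the Macdonald operators in $m$ variables define a GKLO homomorphism of the
unshifted algebra. By Schiffmann and Vasserot~\cite{SV}, its image is the spherical double
affine Hecke algebra of $GL_m$. This algebra is therefore obtained from
$\mathcal U^{(1)}_{q_1,q_2,q_3}$ by making $\psi_{0,0}$ a scalar, and by imposing on the
suitably rescaled $h_{0,k}$ the relations among the power sums $w_1^k+\dots+w_m^k$,
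$k\in\ZZ\setminus\{0\}$. \qed

\subsection{The limit $\hbar\to0$}

Consider the graded form of $Y_\mu$ over $\CC[\hbar]$, with $\deg\hbar=1$ and
$\deg A_i^{(r)}=r$. The kernel of the graded GKLO homomorphism is homogeneous, and the
quotient by it has no $\hbar$-torsion. Setting $\hbar=1$ in Theorem A, we obtain:

\begin{cor}
Over $\CC[\hbar]$, the kernel of $\Phi^\lambda_\mu$ is the $\hbar$-saturation of the ideal
generated by the elements $A_i^{(r)}$, $r>m_i$.
\end{cor}

\begin{rem}\label{rem:E8}
The saturation cannot be omitted. Take $\g=E_8$, $\mu=0$, and let $\lambda$ be the highest
coroot. Then $m_i\ge2$ for all $i$, so the ideal generated by the $A_i^{(r)}$ with $r>m_i$
lies in degrees at least $3$. On the other hand, the slice
$\mathrm{Gr}^{\bar\lambda}_0$ is the closure of the minimal nilpotent orbit. Its ideal
contains nonzero elements of degree $2$, and they lift to the kernel
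by~\cite[Appendix B]{BFN2}. This is the failure of reducedness studied in~\cite{BHY}.
Theorem A shows that the missing relations follow from the others once $\hbar$ is
inverted. We do not address the problem of finding explicit generators of the kernel at
$\hbar=0$, nor the case of parameters that violate (C2).
\end{rem}


\end{document}
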